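\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[round,authoryear]{natbib}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\title{The existence of nontrivial unitaries in the complex group algebra of a torsion-free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
A finitely supported complex function on a group is unitary when its autocorrelation is one at the identity and zero at every other shift. It is trivial when its support is a single point. The unitary form of Kaplansky's unit conjecture asserts that a torsion-free group carries only trivial unitaries. The known counterexamples to the unit conjecture do not decide this assertion, although several are unitary for twisted involutions. We show that it is false for the Promislow group $P$. The algebra $\C[P]$ contains free groups of every finite rank whose nonidentity elements are all nontrivial unitaries. The generators have algebraic coefficients and can be chosen arbitrarily close to the identity in operator norm. We first construct many unitaries with denominators, each equal to the identity at the poles of all the others. An iterated commutator of $2^{14}$ of them then has no denominator. No computer calculation is used. Among the torsion-free crystallographic groups of dimension at most three, $P$ is therefore the only one with a nontrivial unitary.
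\end{abstract}

\section{Introduction}
An element of the complex group algebra $\C[G]$ is a finite sum $u=\sum_g u_gg$, and its \emph{support} is the set of $g$ with $u_g\ne0$. Its adjoint is $u^*=\sum_g\overline{u_g}\,g^{-1}$. The coefficient of $t$ in $uu^*$ is the autocorrelation
\[
 C_u(t)=\sum_{g\in G}u_{tg}\overline{u_g}.
\]
On a finite cyclic group, many functions have zero autocorrelation at all nonidentity shifts. The first rows of circulant weighing matrices are examples. On $\Z^d$, a nonzero finitely supported function with this property has only one term, because the product of its two lexicographically extreme terms cannot cancel. We show that this restriction does not extend to all torsion-free groups.

\begin{definition}\label{def:unitary}
An element $u\in\C[G]$ is \emph{unitary} if $uu^*=u^*u=1$. A unit of $\C[G]$, and in particular a unitary, is \emph{trivial} if it has the form $cg$ with $c\in\C$ and $g\in G$.
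\end{definition}

The problem is a special case of the unit conjecture, which asserts that every unit in the group algebra of a torsion-free group is trivial~\citep{Kaplansky1970}. \citet{Higman1940} proved this assertion for locally indicable groups. The unitary case also has a physical meaning. A unitary of $\C[G]$ is a homogeneous quantum walk on $G$ with finite range and no internal degree of freedom. \citet{Meyer1996} showed that such walks on Euclidean lattices are translations up to a phase. \citet{BDEPT2016} studied them on other groups, including the infinite dihedral group, which has torsion.

The first counterexamples to the unit conjecture were found in the group
\begin{equation}\label{eq:P}
 P=\langle a,b\mid a^{-1}b^2a=b^{-2},\ b^{-1}a^2b=a^{-2}\rangle.
\end{equation}
This is the torsion-free crystallographic group of \citet{HW1935}, and \citet{Promislow1988} proved that it lacks the unique product property. \citet{Gardam2021} found a nontrivial unit in $\mathbb F_2[P]$, and \citet{Murray2021} treated every positive characteristic. \citet{Gardam2023} then found a nontrivial unit of $\C[P]$, defined over the ring $\Z[e^{\pi i/4}]$. Integral units are now known as well; see \citet{BM2026} and the references there.

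\citet{Bartholdi2023} observed that the units of Gardam and Murray are \emph{twisted-unitary}. Their inverses are obtained by inverting the group elements and then applying a further automorphism of the group algebra. \citet{BBM2026} constructed twisted-unitary units modulo all powers of two, and \citet{BM2026} constructed one in $\Z[P]$. Unitary elements over fields with an involution have been studied by Claramunt and Grabowski; see the account in \citet{Tabei2026}.

In characteristic zero the twist cannot be omitted from these examples. Without it, the coefficient of the identity in $uu^*$ is a sum of squared absolute values. Lemma~\ref{lem:integral} shows that, for this reason, no nontrivial unit over a ring of cyclotomic integers is a scalar multiple of a unitary. To our knowledge, no nontrivial unitary has previously been found in the complex group algebra of any torsion-free group. Our first theorem supplies one.

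\begin{theorem}\label{thm:existence}
The complex group algebra of the torsion-free group $P$ contains a nontrivial unitary. Its coefficients can be chosen to be algebraic numbers.
\end{theorem}

The proof begins in a larger algebra, where polynomials in $a^2$ and in $b^2$ are allowed as denominators. Unitaries are plentiful there. We find a family of them with disjoint sets of poles, each member being equal to the identity at the poles of all the others. Taking commutators doubles the guaranteed order of this agreement, while the bound on the pole order grows more slowly. After fourteen steps no pole remains.

Three of the ingredients are familiar. \citet{CP2013} studied units of group algebras of $P$ through localisation and alternating products over an infinite dihedral quotient. The identity in Lemma~\ref{lem:exchange} is an instance of the permutability of simple factors in a loop group, which underlies Bianchi's theorem on B\"acklund transformations~\citep{TU2000}. The behaviour of congruences under commutators is also standard. The additional step here is to place the poles of arbitrarily many unitaries in one common zero set, without increasing the order of the poles.

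A single example does not show how large the unitary group is. The second theorem gives free subgroups and shows that the trivial unitaries are not isolated. We write $\|u\|$ for the operator norm of left multiplication by $u$ on $\ell^2(P)$.

\begin{theorem}\label{thm:free}
Let $r$ be a positive integer and let $\varepsilon>0$. There are unitaries $u_1,\ldots,u_r\in\C[P]$, with algebraic coefficients, which freely generate a free group and satisfy $\|u_i-1\|<\varepsilon$ for every $i$. Every nonidentity element of this free group is a nontrivial unitary.
\end{theorem}

Together with Higman's theorem, Theorem~\ref{thm:existence} decides the question for all torsion-free crystallographic groups of small dimension. In particular, three is the least dimension in which a nontrivial unitary occurs.

\begin{corollary}\label{cor:dimension-three}
Let $G$ be a torsion-free crystallographic group of dimension at most three. Then $\C[G]$ contains a nontrivial unitary if and only if $G\cong P$.
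\end{corollary}
\begin{proof}
By the classification of these groups~\citep[Section 3.5]{Wolf2011}, every nontrivial $G\not\cong P$ maps onto $\Z$. The kernel is trivial, $\Z$, $\Z^2$ or the Klein bottle group. Hence $G$ is poly-$\Z$ and so is locally indicable, and all its units are trivial by \citet{Higman1940}. The converse is Theorem~\ref{thm:existence}.
\end{proof}

These results concern complex coefficients. We do not decide whether $\R[P]$ or $\Q[P]$ contains a nontrivial unitary.

\section{Preliminaries and central denominators}\label{sec:prelim}
We first record the elementary obstruction mentioned in the introduction. It is not needed for the construction.

\begin{lemma}\label{lem:integral}
Let $\mathcal O$ be the ring of integers of a cyclotomic field, and let $u$ be a unit of $\mathcal O[G]$. If $uu^*$ is a scalar, then $u$ is trivial.
\end{lemma}
\begin{proof}
Write $uu^*=c$. Both $u$ and $u^*$ are units of $\mathcal O[G]$, so $c$ is a unit of $\mathcal O$. Suppose that the support contains an element $h$ and at least one other element. Every embedding $\tau$ of the field in $\C$ commutes with complex conjugation, and therefore
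\[
 \tau(c)=\sum_g|\tau(u_g)|^2>|\tau(u_h)|^2.
\]
The product of the left sides over all $\tau$ is one. The product of the right sides is the square of a nonzero integer, a contradiction.
\end{proof}

From now on put $\Lambda=\C[P]$, $x=a^2$ and $y=b^2$. The elements $x,y$ generate a normal subgroup $T\cong\Z^2$, and $P/T$ is the infinite dihedral group generated by the images of $a$ and $b$~\citep{CP2013,Gardam2021}. The relations~\eqref{eq:P} give
\begin{equation}\label{eq:relations}
 ax=xa,\qquad ay=y^{-1}a,\qquad bx=x^{-1}b,\qquad by=yb.
\end{equation}
The \emph{alternating words} $1,a,b,ab,ba,aba,\ldots$ represent the cosets of $T$. They form a basis of $\Lambda$ as a left module over $\C[x^{\pm1},y^{\pm1}]$.

A Laurent polynomial $p$ is \emph{symmetric} if $p(t)=p(t^{-1})$. In that case $p(x)$ and $p(y)$ are central in $\Lambda$. An \emph{admissible denominator} is a product $p(x)q(y)$, where $p$ and $q$ are symmetric and have no zero on the unit circle. Admissible denominators are central, are not zero divisors, and are closed under products and adjoints. Inverting them gives an algebra $\cA\supset\Lambda$ to which $*$ extends. An element $u\in\cA$ with $uu^*=u^*u=1$ is a \emph{rational unitary}.

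Let $F$ be the ring of fractions $f(x,y)/D$, where $f$ is a Laurent polynomial and $D$ is admissible. It is an integral domain, and conjugation by $P$ preserves it. Every element of $\cA$ has a unique expression
\begin{equation}\label{eq:normal-form}
 \sum_w f_w\,w,\qquad f_w\in F,
\end{equation}
as a finite sum over alternating words. We call $f_w$ the \emph{$w$-component}. Interchanging $a$ and $b$ defines an automorphism $\sigma$ of $\cA$, which interchanges $x$ and $y$ and commutes with $*$.

An \emph{$a$-syllable} is an element $f+f'a$ with $f,f'\in F$ and $f'\ne0$. We define $b$-syllables in the same way. The next observation will show that our commutators do not collapse.

\begin{lemma}\label{lem:syllables}
A nonempty product in which $a$-syllables and $b$-syllables alternate does not belong to $F$.
\end{lemma}
\begin{proof}
Suppose that there are $k$ factors, and expand the product. An alternating word of length $k$ arises only by choosing the second term in every factor. Its coefficient is a product of conjugates of nonzero elements of $F$, and is therefore nonzero.
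\end{proof}

We use the convention $[g,h]=ghg^{-1}h^{-1}$. For units $g,h$ in any ring,
\begin{equation}\label{eq:commutator}
 [g,h]-1=\bigl((g-1)(h-1)-(h-1)(g-1)\bigr)g^{-1}h^{-1}.
\end{equation}

\section{Rational unitaries with prescribed zeros and poles}\label{sec:rational}
We need rational unitaries whose denominators depend only on $x$, and which equal the identity at suitable values of $y$ off the unit circle. They come from comparing two products of linear factors with the same norm.

\begin{lemma}\label{lem:exchange}
Let $\gamma,\delta$ be positive real numbers, let $m$ be a positive integer, and let $\xi$ be a complex number with $|\xi|=1$. Put $s=\xi a-\xi^{-1}a^{-1}$ and
\[
 L=(\gamma+y^{2m}s)(\delta+y^{-m}s),\qquad
 R=(\delta+y^ms)(\gamma+y^{-2m}s).
\]
Then
\begin{equation}\label{eq:equal-norms}
 LL^*=L^*L=RR^*=R^*R=(\gamma^2-s^2)(\delta^2-s^2)
\end{equation}
and
\begin{equation}\label{eq:exchange}
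 L-R=(y^m-y^{-m})\bigl(\delta(y^m+y^{-m})-\gamma\bigr)s.
\end{equation}
\end{lemma}
\begin{proof}
We have $s^*=-s$ and, by~\eqref{eq:relations}, $sy=y^{-1}s$. For every integer $k$ it follows that
\[
 (y^ks)^*=-sy^{-k}=-y^ks,\qquad (y^ks)^2=s^2.
\]
For real $c$, the product of $c+y^ks$ with its adjoint, in either order, is thus $c^2-s^2$. The element $s^2=\xi^2x-2+\xi^{-2}x^{-1}$ commutes with $a$ and $y$. This proves~\eqref{eq:equal-norms}. Expansion gives
\begin{align*}
 L&=\gamma\delta+(\delta y^{2m}+\gamma y^{-m})s+y^{3m}s^2,\\
 R&=\gamma\delta+(\gamma y^m+\delta y^{-2m})s+y^{3m}s^2.
\end{align*}
Subtracting gives~\eqref{eq:exchange}.
\end{proof}

Changing $\xi$ rotates the zeros of~\eqref{eq:equal-norms}, regarded as a polynomial in $x$. It does not change the polynomial in $y$ in~\eqref{eq:exchange}. We now choose $\gamma$ and $\delta$ so that two values of $m$ account for many of the rotated zeros.

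\begin{lemma}\label{lem:rho}
For every positive integer $N$, the equation
\begin{equation}\label{eq:rho}
 \rho^{3N}+\rho^{-3N}=\rho+1+\rho^{-1}
\end{equation}
has a least real solution $\rho>1$. This solution is algebraic and tends to one as $N\to\infty$.
\end{lemma}
\begin{proof}
The left side is smaller than the right at $\rho=1$, and larger for all sufficiently large $\rho$. The solutions are roots of a nonzero integer polynomial, so they are algebraic and finite in number. At any fixed $\rho_0>1$, the left side is the larger once $N$ is large enough. There is then a solution in $(1,\rho_0)$.
\end{proof}

Fix $N\ge3$ and this solution $\rho$. Put
\begin{equation}\label{eq:parameters}
\begin{gathered}
 \delta=\rho^{1/2}-\rho^{-1/2},\qquad
 \gamma=\rho^{3/2}-\rho^{-3/2},\qquad
 \kappa=\gamma/\delta=\rho+1+\rho^{-1},\\
 \zeta=e^{\pi i/N},\qquad \omega=\zeta^2,\qquad
 J=\{j\in\Z:1\le j<N/2\}.
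\end{gathered}
\end{equation}
For $j\in J$ and $m\ge1$, define Laurent polynomials
\begin{align*}
 \nu_j(t)&=(\rho^3+\rho^{-3}-\omega^jt-\omega^{-j}t^{-1})
           (\rho+\rho^{-1}-\omega^jt-\omega^{-j}t^{-1}),\\
 d_j(t)&=\nu_j(t)\nu_j(t^{-1}),\\
 h_m(t)&=\delta(t^m-t^{-m})(t^m+t^{-m}-\kappa),\\
 E(t)&=(t^N+t^{-N}-\kappa)(t^{3N}+t^{-3N}-\kappa).
\end{align*}
The polynomials $d_j$ and $E$ are symmetric and take real values on the unit circle. Evaluating them at $x$ or at $y$ therefore gives central self-adjoint elements of $\Lambda$.

\begin{lemma}\label{lem:divisibility}
No $d_j$ has a zero on the unit circle. There is a symmetric Laurent polynomial $E_0$ such that
\[
 E=E_0\prod_{j\in J}d_j\qquad\text{and}\qquad E_0(\rho)=0.
\]
\end{lemma}
\begin{proof}
The zeros of $d_j$ in $\C\setminus\{0\}$ are the eight numbers $\omega^{\pm j}\rho^{\pm1}$ and $\omega^{\pm j}\rho^{\pm3}$, with independent signs. The roots of unity $\omega^{\pm j}$, for $j\in J$, are distinct and differ from one. Hence $\prod_{j\in J}d_j$ has only simple zeros, and $\rho$ is not among them.

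Since $\omega^N=1$, equation~\eqref{eq:rho} shows that the first factor of $E$ vanishes at every $\omega^k\rho^{\pm3}$, and that the second vanishes at every $\omega^k\rho^{\pm1}$. This proves the divisibility and gives $E_0(\rho)=0$. A quotient of symmetric polynomials is symmetric.
\end{proof}

Let $s_j,L_{j,m},R_{j,m}$ be the elements of Lemma~\ref{lem:exchange} for $\xi=\zeta^j$. The common value in~\eqref{eq:equal-norms} is then $\nu_j(x)$. It commutes with $L_{j,m}$ and $R_{j,m}$, and has inverse $\nu_j(x^{-1})/d_j(x)$ in $\cA$. Consequently
\[
 W_{j,m}=L_{j,m}R_{j,m}^{-1}=L_{j,m}R_{j,m}^*\,\nu_j(x)^{-1}
\]
is a rational unitary. Equation~\eqref{eq:exchange} becomes
\begin{equation}\label{eq:W}
 W_{j,m}-1=h_m(y)\,s_jR_{j,m}^{-1}
 \ \in\ (y^m+y^{-m}-\kappa)\,d_j(x)^{-1}\Lambda.
\end{equation}
We combine the values $m=N$ and $m=3N$, and then the two generators of $P$, by putting
\begin{equation}\label{eq:generators}
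 A_j=[W_{j,N},W_{j,3N}],\qquad B_j=\sigma(A_j),\qquad g_j=[A_j,B_j].
\end{equation}
Finally, write
\[
 \Pi=E(x)E(y),\qquad D_j=d_j(x)d_j(y).
\]
By Lemma~\ref{lem:divisibility}, each $D_j$ is admissible and $\Pi=E_0(x)E_0(y)\prod_{j\in J}D_j$. The following proposition thus says that $g_j$ equals the identity at the poles of every other $g_i$. The exponent eight does not depend on $N$.

\begin{proposition}\label{prop:generators}
For every $j\in J$, the element $g_j$ is a rational unitary and
\[
 g_j-1\in\Pi D_j^{-8}\Lambda.
\]
\end{proposition}
\begin{proof}
The rational unitaries form a group preserved by $\sigma$, which gives the first assertion. Both $W_{j,m}$ and its inverse $W_{j,m}^*$ belong to $d_j(x)^{-1}\Lambda$. Hence $A_j^{-1}\in d_j(x)^{-4}\Lambda$, and equations~\eqref{eq:commutator} and~\eqref{eq:W} give
\[
 A_j-1\in E(y)\,d_j(x)^{-4}\Lambda.
\]
Applying $\sigma$ gives $B_j^{-1}\in d_j(y)^{-4}\Lambda$ and $B_j-1\in E(x)\,d_j(y)^{-4}\Lambda$. A second application of~\eqref{eq:commutator} completes the proof.
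\end{proof}

\section{Cancellation of poles in iterated commutators}\label{sec:cancellation}
Each $g_j$ may still have poles. We remove them by taking commutators along a binary tree whose leaves have distinct indices.

Let $I$ be an ordered list of $2^k$ distinct elements of $J$. If $I=(j)$, put $g_I=g_j$. Otherwise let $I'$ and $I''$ be its first and second halves, and put
\[
 g_I=[g_{I'},g_{I''}].
\]
Every $g_I$ is a rational unitary. Write $D_I=\prod_{j\in I}D_j$. Because the indices are distinct, $D_I$ divides $\Pi$ in the centre of $\Lambda$.

\begin{theorem}\label{thm:cancellation}
Let $0\le k\le14$, and let $I$ be a list of $2^k$ distinct elements of $J$. Then
\begin{equation}\label{eq:induction}
 g_I-1\in\Pi^{e_k}D_I^{-f_k}\Lambda,
 \qquad\text{where}\quad e_k=2^k,\quad f_k=2^{k-1}(16-k).
\end{equation}
For $k=14$, the element $g_I$ is a unitary of $\C[P]$ and belongs to $1+E_0(x)\Lambda$.
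\end{theorem}
\begin{proof}
For $k=0$ this is Proposition~\ref{prop:generators}. Suppose that it holds for some $k<14$, and let $I$ have length $2^{k+1}$. Abbreviate $e_k,f_k$ to $e,f$, and note that $f\ge e$.

The elements $\Pi$ and $D_{I'}$ are central and self-adjoint. Taking adjoints in~\eqref{eq:induction}, and using $D_{I'}\mid\Pi$, gives
\[
 g_{I'}^{-1}=g_{I'}^*\in1+\Pi^eD_{I'}^{-f}\Lambda\subset D_{I'}^{\,e-f}\Lambda.
\]
The same holds for $I''$. Since $D_I=D_{I'}D_{I''}$, identity~\eqref{eq:commutator} yields
\[
 g_I-1\in\Pi^{2e}D_I^{-f}D_I^{\,e-f}\Lambda=\Pi^{2e}D_I^{-(2f-e)}\Lambda.
\]
We have $2e=e_{k+1}$ and $2f-e=2^k(15-k)=f_{k+1}$. This proves~\eqref{eq:induction}.

For $k=14$, both exponents equal $2^{14}$. Hence $g_I-1\in(\Pi/D_I)^{2^{14}}\Lambda$. The quotient $\Pi/D_I$ lies in $\Lambda$ and is divisible by $E_0(x)$, which proves the last assertion.
\end{proof}

The ratio $f_k/e_k$ starts at eight and decreases by one half at each step. The number of indices required therefore depends only on the initial pole bound. We can obtain that many by increasing $N$.

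\section{Nontriviality and proof of the existence theorem}\label{sec:nontrivial}
Theorem~\ref{thm:cancellation} produces unitaries with finite support. It remains to exclude the possibility that they are trivial. We do this by showing that the $g_j$ satisfy no group relation.

\subsection{Freeness of the rational unitaries}
Lemma~\ref{lem:syllables} applies once the factors in~\eqref{eq:generators}, and their quotients, are known to be syllables. The first nonconstant term of a series expansion is enough for this purpose.

\begin{lemma}\label{lem:are-syllables}
For distinct $i,j\in J$, the elements $A_j$, $A_j^{-1}$ and $A_i^{-1}A_j$ are $a$-syllables. The elements $B_j$, $B_j^{-1}$ and $B_i^{-1}B_j$ are $b$-syllables.
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the first statement. Put $F_a=F\cap\C(x)[y^{\pm1}]$. All the $W_{j,m}$ lie in the subring $F_a+F_aa$, which is closed under $*$. Expanding rational functions of $x=a^2$ at infinity embeds this subring in the ring of series
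\[
 \sum_{k\le k_0}c_k(y)a^k,\qquad c_k\in\C[y^{\pm1}],\qquad a\,c(y)=c(y^{-1})\,a.
\]
Write $O(a^k)$ for a series with no power of $a$ above the $k$th.

We have $s_j=\zeta^ja+O(a^{-1})$ and $R_{j,m}=\zeta^{2j}y^{3m}a^2+O(a)$. By~\eqref{eq:W},
\[
 W_{j,m}=1+\zeta^{-j}h_m(y)y^{3m}a^{-1}+O(a^{-2}).
\]
Now $h_m(y^{-1})=-h_m(y)$, so~\eqref{eq:commutator} gives
\[
 A_j=1+\omega^{-j}\Delta(y)a^{-2}+O(a^{-3}),\qquad
 \Delta(y)=h_N(y)h_{3N}(y)(y^{6N}-y^{-6N}).
\]
The polynomial $\Delta$ is nonzero and vanishes at one, so it is not constant. Each of the three elements in the statement has an expansion
\begin{equation}\label{eq:expansion}
 1+c\,\Delta(y)a^{-2}+O(a^{-3}),
\end{equation}
where $c$ is $\omega^{-j}$, $-\omega^{-j}$ or $\omega^{-j}-\omega^{-i}$, respectively. In every case $c\ne0$.

Suppose that one of them has zero $a$-component. Then it lies in $F_a$, and so does its adjoint, which is its inverse. A unit of $\C(x)[y^{\pm1}]$ has the form $f(x)y^l$. All coefficients in its expansion are scalar multiples of the one monomial $y^l$. This contradicts~\eqref{eq:expansion}.
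\end{proof}

\begin{proposition}\label{prop:free}
No nonempty reduced word in the elements $g_j^{\pm1}$, $j\in J$, belongs to $F$. In particular, the $g_j$ freely generate a free group.
\end{proposition}
\begin{proof}
In such a word, substitute
\[
 g_j=A_jB_jA_j^{-1}B_j^{-1},\qquad g_j^{-1}=B_jA_jB_j^{-1}A_j^{-1}.
\]
Two factors of the same kind become adjacent only in a subword $g_ig_j^{-1}$ or $g_i^{-1}g_j$. They are then $B_i^{-1}B_j$ or $A_i^{-1}A_j$, and $i\ne j$ because the word is reduced. Treat each such pair as one factor. These pairs are separated by the two middle factors of each substituted letter. By Lemma~\ref{lem:are-syllables}, the result is a nonempty alternating product of syllables. Lemma~\ref{lem:syllables} now applies.
\end{proof}

\subsection{Unitaries with finite support}
The preceding proposition gives a support element outside $T$. The congruence in Theorem~\ref{thm:cancellation} gives another one inside $T$.

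\begin{proposition}\label{prop:nontrivial}
Let $I_1,\ldots,I_r$ be pairwise disjoint lists, each consisting of $2^{14}$ distinct elements of $J$. The unitaries $g_{I_1},\ldots,g_{I_r}\in\C[P]$ freely generate a free group, and every nonidentity element of that group is nontrivial. All their coefficients belong to the number field $K=\Q(\rho^{1/2},\zeta)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:free}, we may regard the $g_j$ as a basis of a free group. Nonidentity elements written in pairwise disjoint subsets of a basis freely generate a free subgroup. In particular, two such elements do not commute. Induction on the length of $I$ shows that $g_I\ne1$, and it follows that $g_{I_1},\ldots,g_{I_r}$ are free generators.

Let $u\ne1$ belong to the group they generate. By Proposition~\ref{prop:free}, $u\notin F$, so its support contains an element outside $T$. The generators are congruent to one modulo the two-sided ideal $E_0(x)\Lambda$, and hence so is $u$. Since $E_0(\rho)=0$, the component $f_1$ of $u$ in~\eqref{eq:normal-form} satisfies $f_1(\rho,y)=1$. Thus $f_1\ne0$, and the support also meets $T$.

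Finally, the definitions use only constants from $K$, and $K$ is closed under complex conjugation. Each component of $u$ is therefore a rational function over $K$. It is also a Laurent polynomial, so its coefficients lie in $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Take $N=2^{15}+1$, so that $J=\{1,\ldots,2^{14}\}$. Apply Proposition~\ref{prop:nontrivial} to the single list $(1,\ldots,2^{14})$.
\end{proof}

\section{Explicit operator-norm bounds}\label{sec:norm}
For large $N$, the element $W_{j,m}$ differs appreciably from the identity only where $x$ is close to $\omega^{-j}$. We use two widely separated indices to make the whole commutator close to the identity.

The elements $x$ and $y$ act as unitary operators on $\ell^2(P)$. Every admissible denominator therefore acts invertibly, and the left regular representation extends to a $*$-representation of $\cA$. Let $\cH_+$ and $\cH_-$ be the spectral subspaces of $x+x^{-1}$ for the intervals $[0,2]$ and $[-2,0)$. They are orthogonal complements. Both are invariant under $\cA$, because $x+x^{-1}$ is central. Put
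\[
 J_+=\{j\in J:j\ge3N/8\},\qquad J_-=\{j\in J:j\le N/8\}.
\]

\begin{lemma}\label{lem:norm}
Suppose that $\delta\le1$. If a list $I$ of $2^{14}$ distinct elements of $J$ meets both $J_+$ and $J_-$, then $\|g_I-1\|\le2^{23}\delta$.
\end{lemma}
\begin{proof}
Fix a sign, choose $j\in I\cap J_\pm$, and restrict all operators to $\cH_\pm$. The spectrum of $x$ lies in the closed right half of the unit circle on $\cH_+$, and in the closed left half on $\cH_-$. In either case, the spectrum of $\omega^jx$ is at angular distance at least $\pi/4$ from one. Hence
\[
 -s_j^2=(1-\omega^jx)^*(1-\omega^jx)\ge4\sin^2(\pi/8)>\tfrac14.
\]
By~\eqref{eq:equal-norms}, $R_{j,m}^*R_{j,m}\ge1/16$, so $\|R_{j,m}^{-1}\|\le4$. We also have $\|s_j\|\le2$. Since $\kappa=\delta^2+3\le4$, we have $\|h_m(y)\|\le12\delta$. Equation~\eqref{eq:W} gives
\[
 \|W_{j,m}-1\|\le96\delta.
\]

For unitary operators $g$ and $h$,
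\[
 \|[g,h]-1\|=\|gh-hg\|\le2\min\{\|g-1\|,\|h-1\|\}.
\]
Sixteen nested commutators lead from $W_{j,N}$ to $g_I$: two in~\eqref{eq:generators} and fourteen in Section~\ref{sec:cancellation}. Thus $\|g_I-1\|\le2^{16}\cdot96\delta\le2^{23}\delta$ on each of $\cH_+$ and $\cH_-$, and so on their sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
As $N\to\infty$, the sizes of $J_+$ and $J_-$ tend to infinity, and $\delta\to0$ by Lemma~\ref{lem:rho}. Choose $N$ so large that $\delta\le1$ and $2^{23}\delta<\varepsilon$, and that there are $r$ disjoint lists of $2^{14}$ distinct indices, each meeting both $J_+$ and $J_-$. Let $u_1,\ldots,u_r$ be the corresponding commutators. Proposition~\ref{prop:nontrivial} and Lemma~\ref{lem:norm} give all the assertions.
\end{proof}

\section{Consequences for orthonormal translates and group bases}\label{sec:consequences}
Theorem~\ref{thm:free} can be stated without reference to the group algebra. It also shows that the new unitaries cannot all be turned into translations by a change of basis.

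\begin{corollary}\label{cor:translates}
There is a finitely supported function $u$ on $P$, with at least two nonzero values, whose left translates form an orthonormal basis of $\ell^2(P)$. It can be chosen so that left multiplication by $u$ is not unitarily equivalent to left multiplication by any trivial unitary.
\end{corollary}
\begin{proof}
Take a nontrivial unitary $u$ with $\|u-1\|<2$. Right multiplication by $u$ is a unitary operator, and it sends the standard basis to the translates $gu$. For the second assertion, note that $u$ is not scalar and that $-1$ is not in its spectrum. A trivial unitary $cg$ is scalar if $g=1$. Otherwise $g$ has infinite order, and the spectrum of $cg$ is the whole unit circle.
\end{proof}

When all unitaries of $\C[G]$ are trivial, the involution determines the basis $G$ up to scalar factors. For $P$ it does not.

\begin{corollary}\label{cor:automorphism}
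Some inner $*$-automorphism of $\C[P]$ sends $a$ or $b$ to a nontrivial unitary.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:free} with $r=2$ and $\varepsilon=1/2$. Suppose that $u_1au_1^*$ and $u_1bu_1^*$ are both trivial. Then $u_1gu_1^*$ is trivial for every $g\in P$, and $\|u_1gu_1^*-g\|<1$. Trivial unitaries with different supports are at distance at least $\sqrt2$. Hence $u_1gu_1^*=\chi(g)g$ for a character $\chi$ of $P$. The relations~\eqref{eq:P} give $\chi^4=1$, so $u_1^4$ is central. This is impossible, because $u_1$ and $u_2$ are free generators.
\end{proof}

\section{Conclusion}
The unit conjecture remains false when it is restricted to unitaries for the standard involution of a complex group algebra. For the Promislow group, nontrivial unitaries generate free groups and occur in every norm neighbourhood of the identity. Thus absence of torsion does not prevent a finitely supported function with several terms from having zero autocorrelation at every nonidentity shift.

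The construction separates two requirements. Unitarity holds from the start, because every element is a word in rational unitaries. Finite support is obtained afterwards, by cancelling poles against zeros. The cost is length. The element used for Theorem~\ref{thm:existence} is specified completely by~\eqref{eq:rho}, \eqref{eq:parameters} and~\eqref{eq:generators}, but it is a word of length $4^{14}$ in the $g_j$. We have not expanded it or tried to minimise its support.

Complex coefficients enter through the rotations $a\mapsto\zeta^ja$, which supply the disjoint sets of poles. A real or rational example would require a replacement for this step. A rational example would give an element $v\in\Z[P]$ with at least two terms for which $vv^*$ is an integer. Its existence remains open.

\setlength{\bibsep}{3pt}
\begin{thebibliography}{99}

\bibitem[Bartholdi(2023)]{Bartholdi2023}
Bartholdi, L. (2023). On Gardam's and Murray's units in group rings. \emph{Algebra and Discrete Mathematics} 35, 22--29.

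\bibitem[Bartholdi et~al.(2026)]{BBM2026}
Bartholdi, L., Beloshapka, I. and Mikhailov, R. (2026). On symmetric and twisted-unitary modular units in group rings. arXiv:2609.29273.

\bibitem[Bartholdi and Mikhailov(2026)]{BM2026}
Bartholdi, L. and Mikhailov, R. (2026). Twisted-unitary units in the integral group ring of the Promislow group. arXiv:2612.05945.

\bibitem[Bisio et~al.(2016)]{BDEPT2016}
Bisio, A., D'Ariano, G.~M., Erba, M., Perinotti, P. and Tosini, A. (2016). Quantum walks with a one-dimensional coin. \emph{Physical Review A} 93, 062334.

\bibitem[Craven and Pappas(2013)]{CP2013}
Craven, D.~A. and Pappas, P. (2013). On the unit conjecture for supersoluble group algebras. \emph{Journal of Algebra} 394, 310--356.

\bibitem[Gardam(2021)]{Gardam2021}
Gardam, G. (2021). A counterexample to the unit conjecture for group rings. \emph{Annals of Mathematics} 194, 967--979.

\bibitem[Gardam(2023)]{Gardam2023}
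Gardam, G. (2023). Non-trivial units of complex group rings. arXiv:2312.05240.

\bibitem[Hantzsche and Wendt(1935)]{HW1935}
Hantzsche, W. and Wendt, H. (1935). Dreidimensionale euklidische Raumformen. \emph{Mathematische Annalen} 110, 593--611.

\bibitem[Higman(1940)]{Higman1940}
Higman, G. (1940). The units of group-rings. \emph{Proceedings of the London Mathematical Society} (2) 46, 231--248.

\bibitem[Kaplansky(1970)]{Kaplansky1970}
Kaplansky, I. (1970). ``Problems in the theory of rings'' revisited. \emph{American Mathematical Monthly} 77, 445--454.

\bibitem[Meyer(1996)]{Meyer1996}
Meyer, D.~A. (1996). On the absence of homogeneous scalar unitary cellular automata. \emph{Physics Letters A} 223, 337--340.

\bibitem[Murray(2021)]{Murray2021}
Murray, A.~G. (2021). More counterexamples to the unit conjecture for group rings. arXiv:2106.02147.

\bibitem[Promislow(1988)]{Promislow1988}
Promislow, S.~D. (1988). A simple example of a torsion-free, non unique product group. \emph{Bulletin of the London Mathematical Society} 20, 302--304.

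\bibitem[Tabei(2026)]{Tabei2026}
Tabei, M. (2026). A compactness theorem for twisted-unitary elements of integral group rings, with a certified route to the theta-unitary Case A at window B(4) of the Promislow group. arXiv:2609.25015.

\bibitem[Terng and Uhlenbeck(2000)]{TU2000}
Terng, C.-L. and Uhlenbeck, K. (2000). B\"acklund transformations and loop group actions. \emph{Communications on Pure and Applied Mathematics} 53, 1--75.

\bibitem[Wolf(2011)]{Wolf2011}
Wolf, J.~A. (2011). \emph{Spaces of Constant Curvature}, 6th edition. AMS Chelsea Publishing, Providence.

\end{thebibliography}
\end{document}
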